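\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}

\title[Sharp regularity criteria for set-indexed L\'evy processes]{Sharp regularity criteria for set-indexed L\'evy processes and the growth of greedy lattice animals}
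\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which L\'evy processes have regular sample paths when they are indexed by lower layers, by convex sets, or by subgraphs with a given number of bounded derivatives, in every dimension. The necessary and sufficient condition is an explicit integral test on the L\'evy measure. It takes three forms: a Lorentz-type condition in low dimensions, a moment condition in high dimensions, and a logarithmically corrected condition at the transition. The transition occurs in dimension three for lower layers and in dimension five for convex sets.

As an application of the method, we prove that greedy lattice animals and directed last passage times in $\Z^d$ grow linearly if and only if the weights belong to the Lorentz space $L^{d,\,2d/(d+1)}$.
\end{abstract}

\maketitle

\section{Introduction}

The sample paths of a process indexed by sets depend on the indexing collection as much as on the law of the process. In the Gaussian case this dependence is understood, through Dudley's entropy bound \cite{Du73} and Talagrand's majorizing measure theorem (see \cite{Ta21}). In the framework of Ivanoff and Merzbach \cite{IM}, Herbin and Richard \cite{HR} obtained a Kolmogorov criterion for processes which need not be Gaussian. Their hypothesis forces the covering numbers to grow polynomially. It therefore excludes the classical large collections: lower layers, convex sets and sets with smooth boundaries. There they turn to a much weaker property, the pointwise continuity of \cite{HM}. Some weakening is unavoidable for Brownian motion, which is unbounded on the lower layers of $[0,1]^2$ and on the convex subsets of $[0,1]^3$ \cite{Du79}. Processes with jumps can behave better, and the question is to know which ones do.

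For L\'evy processes, this question was raised in 1984 by Adler and Feigin \cite{AF} and by Bass and Pyke \cite{BP}, who gave sufficient conditions in terms of entropy with inclusion. When the entropy is of order $\varepsilon^{-r}$ with $r\geq1$, these conditions cover the stable processes of index smaller than $1+1/r$. Since then, Bednorz and Martynek \cite{BM} have proved Talagrand's conjecture on the suprema of infinitely divisible processes. Their theorem reduces boundedness to the existence of a suitable decomposition of the index set, which remains to be found in each case. To our knowledge, no necessary and sufficient condition on the L\'evy measure was known for any of the above collections with $r\geq 1$.

Section~\ref{sec:setting} states such a condition for all of them. Let $\sigma^2$ be the Gaussian variance and $\nu$ the L\'evy measure, and put $U(x)=\sigma^2/x^2+\int\min(1,y^2/x^2)\,\nu(dy)$. By Theorem~\ref{th:main}, the process has a bounded version if and only if
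\[
\int_0^1\Psi_r\big(x^{1+1/r}U(x)\big)\frac{dx}{x}<\infty,
\qquad
\Psi_r(u)=\begin{cases}u^{2r/(r+2)}&\text{if }1\leq r<2,\\ u\sqrt{\log(e+1/u)}&\text{if }r=2,\\ u&\text{if }r>2.\end{cases}
\]
In that case it also has a version which is outer continuous and has limits along increasing sequences. The exponent is $r=d-1$ for the lower layers of $[0,1]^d$ and $r=(d-1)/2$ for its convex subsets.

\medskip

Entropy used one scale at a time does not reach this threshold. The boundary of a set cannot oscillate at full strength on all scales, because its oscillations share a finite Sobolev energy. This principle is behind the factor $(\log n)^{3/4}$ in the planar matching theorems of Leighton and Shor \cite{LS} and of Rhee and Talagrand \cite{RT}, and behind Talagrand's ellipsoid theorem \cite{Ta21}; see \cite{AGGT,COPW} for recent work on planar matching. With jumps, a second mechanism appears: a boundary can send out a thin spike to capture a single jump. The three forms of $\Psi_r$ correspond to a point having positive, barely zero, or zero Sobolev capacity.

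Sufficiency is proved in Section~\ref{sec:suff}. We use chaining with truncation, as in \cite{BP,Os}, but the number of approximations at each scale is governed by a square function of Dorronsoro--Jones type \cite{Do,Jo}. Necessity is proved in Section~\ref{sec:nec}. We deform a boundary successively towards the favourable parts of the noise, in the spirit of \cite{Du79,RT}, and then restore its smoothness by a Lusin-type truncation.

\medskip

In Section~\ref{sec:appl}, boundaries are replaced by curves. Cox, Gandolfi, Griffin and Kesten \cite{CGGK} asked when the maximal weight of a connected set of $n$ sites of $\Z^d$ grows linearly in $n$. For i.i.d.\ weights $\xi\geq0$, the condition $\EE[\xi^d]<\infty$ is necessary. Martin \cite{Ma02,Ma04} proved that $\int_0^\infty\PP(\xi>x)^{1/d}dx<\infty$ is sufficient, for this model and for directed last passage percolation. Ganguly, Ginsburg and Nam \cite{GGN} showed that a finite second moment does not suffice in the plane, by a multiscale construction on which our lower bound is modelled. Theorem~\ref{th:animals} closes the gap in every dimension: both models grow linearly exactly when
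\[
\int_1^\infty\big(x^d\,\PP(\xi>x)\big)^{2/(d+1)}\frac{dx}{x}<\infty .
\]

\section{Set-indexed L\'evy processes on large collections}\label{sec:setting}

\subsection{Indexing collections}

Let $d\geq2$, $m=d-1$ and $\T=[0,1]^d$. The Lebesgue measure of $A$ is $|A|$. We write $\|f\|_{s,\infty}$ for the largest essential supremum of the partial derivatives of $f$ of order at most $s$, and $H^s$ for the $L^2$ Sobolev space.

\begin{definition}\label{def:coll}
The collection $\A$ and its \emph{order} $s$ are one of the following.
\begin{enumerate}[(a)]
\item The \emph{lower layers}, that is, the closed sets $A\subseteq\T$ such that $[0,p]\subseteq A$ for all $p\in A$. Here $s=1$.
\item The compact \emph{convex subsets} of $\T$. Here $s=2$.
\item The \emph{subgraphs} $\{(y,z)\in\T:z\leq f(y)\}$ of the functions $f:[0,1]^m\to[0,1]$ with $\|f\|_{s,\infty}\leq1$. Here $s\geq1$ is any integer.
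\end{enumerate}
In each case we set $r=m/s$ and $\alpha=1+1/r$.
\end{definition}

The entropy of $\A$ for the distance $|A\triangle B|$ is of order $\varepsilon^{-r}$. When $r<1$, every L\'evy process is regular on $\A$ by \cite{Du73,BP}. \emph{We assume from now on that $r\geq1$}, so that $1<\alpha\leq2$. The letters $C$ and $c$ denote positive constants which depend only on $d$ and $\A$, and $\asymp$ denotes equality up to such constants.

\subsection{The integral criterion}

A \emph{L\'evy process} with triplet $(b,\sigma^2,\nu)$ is a family $X=\{X_A\}$ indexed by the Borel subsets of $\T$, additive and independent on disjoint sets, such that
\[
\log\EE\big[e^{itX_A}\big]=|A|\Big(ibt-\frac{\sigma^2t^2}{2}+\int\big(e^{itx}-1-itx\one_{\{|x|\leq1\}}\big)\nu(dx)\Big).
\]
Its jumps form a Poisson process $\Pi$ on $\T\times\R$ with intensity $dp\,\nu(dx)$. For $0<\varepsilon\leq1$, let
\[
X^\varepsilon_A=b|A|+\sum_{(p,x)\in\Pi,\ |x|>\varepsilon}x\,\one_A(p)-|A|\int_{\varepsilon<|x|\leq1}x\,\nu(dx).
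\]
This is a finite signed measure. If $\sigma=0$, then $X^\varepsilon_A\to X_A$ in probability as $\varepsilon\to0$. With $U$ and $\Psi_r$ as in the introduction, we put
\[
u(x)=x^\alpha U(x),\qquad I(X)=\int_0^1\Psi_r(u(x))\frac{dx}{x}.
\]

\begin{theorem}\label{th:main}
Let $\A$ be as in Definition~\ref{def:coll}, with $r\geq1$, and let $X$ be a L\'evy process. The following are equivalent.
\begin{enumerate}[(i)]
\item $\{X_A;\ A\in\A\}$ has a version with almost surely bounded sample paths.
\item $\sigma=0$ and, for some sequence $\varepsilon_n\downarrow0$, almost surely $X^{\varepsilon_n}$ converges uniformly on $\A$.
\item $I(X)<\infty$.
\end{enumerate}
\end{theorem}

The implication (ii)$\Rightarrow$(i) is clear. The limit in (ii) is a uniform limit of signed measures. Hence, almost surely, $X_{A_n}$ converges for every sequence in $\A$ whose indicators converge pointwise, and the limit is $X_A$ if $\one_{A_n}\to\one_A$ with $A\in\A$. Boundedness thus implies outer continuity and the existence of limits along increasing sequences.

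\begin{corollary}
A L\'evy process has a bounded version if and only if $\sigma=0$ and the integral in the following table is finite.
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|l}
\text{Lower layers}&\text{Convex sets}&\text{Integral}\\ \hline
d=2&d=3&\int_0^1(x^2U(x))^{2/3}\,dx/x\\
&d=4&\int_0^1(x^{5/3}U(x))^{6/7}\,dx/x\\
d=3&d=5&\int_0^1\Psi_2(x^{3/2}U(x))\,dx/x\\
d\geq4&&\int_{|x|\leq1}|x|^{d/(d-1)}\,\nu(dx)\\
&d\geq6&\int_{|x|\leq1}|x|^{(d+1)/(d-1)}\,\nu(dx)
\end{array}
\]
\end{corollary}

\begin{proof}
Since $u(x)\geq\sigma^2$ on $(0,1]$, condition (iii) forces $\sigma=0$. The last two lines follow from Fubini's theorem.
\end{proof}

\begin{example}
Let $\sigma=0$ and $\nu(dx)=|x|^{-1-\alpha}(\log1/|x|)^{-\beta}dx$ near the origin. The process is regular if and only if $\beta>5/2$ when $r=1$, $\beta>1/2+1/r$ when $1<r<2$, and $\beta>1$ when $r\geq2$. Now take $r\geq 2$ and $\beta=1$, and multiply the density by $(\log\log1/|x|)^{-\gamma}$. The condition becomes $\gamma>3/2$ when $r=2$, and $\gamma>1$ when $r>2$.
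\end{example}

\subsection{The three regimes}

For $0<\tau\leq1$, define
\[
\kappa(\tau)=\tau^2\ \ (r<2),\qquad\kappa(\tau)=\frac{\tau^2}{\log(e/\tau)}\ \ (r=2),\qquad\kappa(\tau)=\tau^r\ \ (r>2).
\]
Consider lifting one point of a graph by $h=\tau\ell^s$, with a perturbation that lives in a cube of side $\ell$ and has bounded derivatives of order $s$. This costs an $H^s$ energy of order $\kappa(\tau)\ell^m$. Both halves of the proof compare this cost with the size $x$ of the jumps available in a slab of volume $\ell^mh$.

The function $\kappa$ is an increasing bijection of $(0,1]$, and $\kappa(\tau)/\tau$ is increasing. Hence $\tau$ and $\kappa(\tau)/\tau$ never vary by a larger factor than $\kappa(\tau)$ does. Direct computations give
\begin{equation}\label{eq:Psi}
\Psi_r\big(\kappa(\tau)^\alpha/\tau\big)\asymp\kappa(\tau),\qquad t^{1/2}\Psi_r(v)\leq\Psi_r(tv)\leq t\,\Psi_r(v)\quad(t\geq1).
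\end{equation}
In particular, $\Psi_r$ is increasing and subadditive. Since $m\alpha=m+s$, the relations $h=\tau\ell^s$ and $x=\kappa(\tau)\ell^m$ imply
\begin{equation}\label{eq:slab}
\ell^mh=x^\alpha\,\tau/\kappa(\tau)^\alpha.
\end{equation}
Under these relations, (\ref{eq:Psi}) shows that for every $V\geq0$,
\begin{equation}\label{eq:key}
\Psi_r(x^\alpha V)\leq\kappa(\tau)\ \Rightarrow\ \ell^mhV\leq C,\qquad
\Psi_r(x^\alpha V)\geq\kappa(\tau)\ \Rightarrow\ \ell^mhV\geq c.
\end{equation}
Finally, $U(x)$ is nonincreasing and $x^2U(x)$ is nondecreasing, so that $u(x')\asymp u(x)$ for $x\leq x'\leq2x$.

\section{Regularity under the integral condition}\label{sec:suff}

\subsection{Approximation of boundaries}

Let $\ell_i=2^{-i}$ and let $\D_i$ be the family of dyadic cubes of side $\ell_i$ in $[0,1]^m$. The parent of a cube $Q$ is $\widehat Q$. The first lemma describes each set by a function.

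\begin{lemma}\label{lem:param}
To each nonempty $A\in\A$ one can attach a function $f_A:[0,1]^m\to\R^{2d}$, with $\|f_A\|_{s,\infty}\leq C$, so that the following holds for every $C_1$, with a constant $C'=C'(C_1,\A)$. Given $A$, $i$ and numbers $0<e_Q\leq C_1\ell_i^s$ $(Q\in\D_i)$, there is a Borel set $\Delta\subseteq\T$ with
\[
|\Delta|\leq C'\ell_i^m\sum_{Q\in\D_i}e_Q,
\]
which contains $A\triangle A'$ whenever $\sup_Q|f_A-f_{A'}|\leq e_Q$ for all $Q\in\D_i$.
\end{lemma}

The proof is given in Appendix~\ref{app:param}. Now fix $f$ with $\|f\|_{s,\infty}\leq C$. Let $P_Qf$ be its $L^2(Q)$ projection on the polynomials of degree at most $s$, and let $b_Q=\sup_Q|P_Qf-P_{\widehat Q}f|$. Taylor's formula shows that $\sup_Q|f-P_Qf|$ and $b_Q$ are at most $C\ell_i^s$ for $Q\in\D_i$. We also have the classical square function estimate (see Appendix~\ref{app:square})
\begin{equation}\label{eq:square}
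\sum_{k\geq1}\ell_k^{m-2s}\sum_{R\in\D_k}b_R^2\leq C.
\end{equation}

The next lemma is the point where the three regimes appear. Let $(w_i)_{i\geq0}$ satisfy
\begin{equation}\label{eq:w}
0<w_i\leq1,\qquad2^{-1/2}\leq w_{i+1}/w_i\leq2^{1/2},\qquad\sum_iw_i\leq C,
\end{equation}
and set $\tau_i=\kappa^{-1}(w_i)$, $h_i=\tau_i\ell_i^s$ and $x_i=w_i\ell_i^m$. Then $h_{i+1}\asymp h_i$ and $x_{i+1}\leq2^{-1/2}x_i$.

\begin{lemma}\label{lem:energy}
We have
\[
\sum_{i\geq0}x_i\sum_{Q\in\D_i}\Big(1+\frac{\sup_Q|f-P_Qf|}{h_i}\Big)\leq C.
\]
\end{lemma}

\begin{proof}
Put $\gamma_i=x_i/h_i$. We first find thresholds $t_{ik}$, for $i<k$, such that for all $v>0$,
\begin{equation}\label{eq:thr}
\sum_{k>i}\min(t_{ik},\ell_k^s)\leq Ch_i,\qquad\sum_{i<k}\gamma_i\one_{\{t_{ik}<v\}}\leq Cv\,\ell_k^{m-2s}.
\end{equation}

If $r<2$, take $t_{ik}=h_i2^{-(k-i)/2}$. The first inequality is clear. The second sum is at most
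\[
v\sum_{i<k}\gamma_i/t_{ik}=v\,\ell_k^{m-2s}\sum_{i<k}2^{(k-i)(m-2s+1/2)},
\]
and $m-2s\leq-1$.

If $r\geq2$, take $t_{ik}=\gamma_i\ell_k^{2s-m}$. Since $\gamma_i=\ell_i^{m-s}\kappa(\tau_i)/\tau_i$ and $m-s\geq1$, we have $\gamma_{i+1}\leq2^{-1/2}\gamma_i$. This gives the second inequality. For the first one, we distinguish two cases. When $r=2$, we have $t_{ik}=\gamma_i=h_i/\log(e/\tau_i)$, and at most $C\log(e/\tau_i)$ indices $k>i$ satisfy $\ell_k^s>\gamma_i$. When $r>2$, we have $t_{ik}=h_i^{r-1}(\ell_k^s)^{2-r}$, and the sum consists of two geometric series which meet where $\ell_k^s\asymp h_i$. This proves (\ref{eq:thr}).

Let $Q\in\D_i$ and $y\in Q$. Then $|f(y)-P_Qf(y)|$ is at most the sum of the $b_R$ along a nested sequence of cubes $R\subsetneq Q$ containing $y$. Separating the terms below the thresholds, we get
\[
\sup_Q|f-P_Qf|\leq Ch_i+\sum_{k>i}\ \sum_{R\in\D_k,\,R\subset Q}b_R\one_{\{b_R>t_{ik}\}}.
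\]
The sum in the statement is therefore at most
\[
C\sum_iw_i+\sum_{k\geq1}\sum_{R\in\D_k}b_R\sum_{i<k}\gamma_i\one_{\{t_{ik}<b_R\}},
\]
which is bounded by (\ref{eq:w}), (\ref{eq:thr}) and (\ref{eq:square}).
\end{proof}

\subsection{A maximal inequality}

\begin{proposition}\label{prop:max}
There exists $\eta_0>0$ with the following property. Let $Y$ be a centred L\'evy process without Gaussian part, whose L\'evy measure $\nu$ is carried by $\{\varepsilon\leq|x|\leq1\}$ for some $\varepsilon>0$. If $I(Y)\leq\eta_0$, then $\sup_{A\in\A}|Y_A|$ is dominated by a random variable of mean at most $C$.
\end{proposition}

\begin{proof}
\emph{Choice of the scales.} Let $a(t)=\Psi_r(u(2^{-t}))$ for $t\geq0$. Since $\sum_j\sup_{[j,j+1]}a\leq CI(Y)$, we can choose $\eta_0$ so that this sum is at most $1$. With $\delta=1/(4m)$, put
\[
w(t)=\max\Big(2^{-\delta t},\ \sup_{t'\geq0}a(t')2^{-\delta|t-t'|}\Big).
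\]
Then $a\leq w\leq1$, $w(0)=1$, $\int_0^\infty w\leq C$, and $\log_2w$ is $\delta$-Lipschitz. Define $t_i$ by $t_i+\log_2w(t_i)=mi$, and let $w_i=w(t_i)$. We have $t_0=0$ and $1/2\leq t_{i+1}-t_i\leq2m$, so (\ref{eq:w}) holds. Moreover $x_i=2^{-t_i}$, whence $\Psi_r(u(x_i))\leq w_i$. By (\ref{eq:key}),
\begin{equation}\label{eq:hU}
\ell_i^mh_iU(x_{i+1})\leq C,\qquad U(x_0)\leq C.
\end{equation}

\emph{Coding of the sets.} Let $A\neq\emptyset$ and $f=f_A$. For $Q\in\D_k$, write $P_Qf$ in the variable which rescales $Q$ to the unit cube, and round its coefficients to $h_k\Z$. Call the result $\widetilde P_Q$, and let $D_Q$ be the least positive integer such that $\sup_Q|f-\widetilde P_Q|\leq D_Qh_k$. Note that $D_Qh_k\leq C\ell_k^s$. The \emph{$i$-th record} of $A$ is the family $\omega=(\widetilde P_Q,D_Q)$, where $Q\in\D_k$ and $k\leq i$. Put
\[
N_k=\sum_{Q\in\D_k}D_Q,\qquad\overline N_i(\omega)=\sum_{k\leq i}N_k.
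\]
By Lemma~\ref{lem:energy} and the geometric decay of $x_i$, uniformly in $A$,
\begin{equation}\label{eq:budget}
\sum_ix_i\overline N_i\leq C\sum_kx_kN_k\leq C.
\end{equation}

For $Q\in\D_k$ with $k\geq 1$, we have $\sup_Q|\widetilde P_Q-\widetilde P_{\widehat Q}|\leq C(D_Q+D_{\widehat Q})h_k$. Given $\widetilde P_{\widehat Q}$ and these two integers, there are thus at most $e^{C(D_Q+D_{\widehat Q})}$ possibilities for $\widetilde P_Q$. There are at most $C$ possibilities at the root. Hence at most $e^{C\overline N_i}$ records share given values of the $D_Q$. Since $\sum_{D\geq1}e^{-D}\leq1$, summing over the $i$-th records gives, for some constant $C_2$,
\begin{equation}\label{eq:kraft}
\sum_\omega e^{-C_2\overline N_i(\omega)}\leq1.
\end{equation}

For each $i$-th record, choose a set $A_i\in\A$ having this record. Lemma~\ref{lem:param}, with $e_Q=2D_Qh_i$, provides a set $\Delta_i$ which contains $A\triangle A_i$ for every $A$ with this record. By (\ref{eq:hU}),
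\begin{equation}\label{eq:bracket}
|\Delta_i|\,U(x_{i+1})\leq CN_i.
\end{equation}
Put $A_{-1}=\emptyset$ and $\Delta_{-1}=\T$. The $i$-th record determines the earlier ones, so $A_i\triangle A_{i-1}\subseteq\Delta_{i-1}$.

\emph{Chaining.} Let $Y^i$ be the compensated sum of the jumps with $|x|\leq x_i$. Thus $Y^0=Y$, and $Y^i=0$ for large $i$. We have
\[
Y_A=\sum_i\big(Y^i_{A_i}-Y^i_{A_{i-1}}\big)+\sum_i\Big((Y^i-Y^{i+1})_A-(Y^i-Y^{i+1})_{A_i}\Big).
\]
Let $\pi_i$ be the number of jumps located in $\Delta_i$ with $x_{i+1}<|x|\leq x_i$. Then $|Y_A|\leq\sum_ix_iT_i$, where
\[
T_i=x_i^{-1}\big|Y^i_{A_i}-Y^i_{A_{i-1}}\big|+\pi_i+\EE[\pi_i]
\]
depends on $A$ only through its $i$-th record. The variable $\pi_i$ is Poisson, with mean at most $|\Delta_i|U(x_{i+1})$. Since $e^v-1-v\leq v^2$ for $|v|\leq1$, we also have
\[
\log\EE\exp\big(\pm x_i^{-1}(Y^i_{A_i}-Y^i_{A_{i-1}})\big)\leq|\Delta_{i-1}|\,U(x_i).
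\]
By (\ref{eq:hU}), (\ref{eq:bracket}) and the Cauchy--Schwarz inequality, $\EE[e^{T_i(\omega)/2}]\leq e^{C\overline N_i(\omega)}$ for each record $\omega$. In view of (\ref{eq:kraft}), for $C_3$ large enough the variable
\[
Z_i=\sum_\omega\exp\big(T_i(\omega)/2-C_3\overline N_i(\omega)\big)
\]
has mean at most $1$. For every record, $T_i\leq2C_3\overline N_i+2Z_i$. By (\ref{eq:budget}), we conclude that $\sup_A|Y_A|\leq C+2\sum_ix_iZ_i$.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(ii) in Theorem~\ref{th:main}]
We have seen that (iii) forces $\sigma=0$. Let $X^{\leq\varepsilon}$ be the compensated sum of the jumps with $|x|\leq\varepsilon$. By dominated convergence, $I(X^{\leq\varepsilon})\to0$ as $\varepsilon\to0$. Multiplying a process by $T\geq1$ replaces $u(x)$ by $T^\alpha u(x/T)$, and so multiplies $I$ by at most $T^\alpha$.

We can therefore choose a decreasing sequence $\varepsilon_n\leq2^{-n}$ with $I(2^nX^{\leq\varepsilon_n})\leq\eta_0$. Proposition~\ref{prop:max} applies to $2^n(X^{\varepsilon_{n+1}}-X^{\varepsilon_n})$. It shows that $\sum_n\sup_A|X_A^{\varepsilon_{n+1}}-X_A^{\varepsilon_n}|$ is almost surely finite.
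\end{proof}

\section{Unboundedness when the integral diverges}\label{sec:nec}

\subsection{Preliminaries}

\noindent{\bf Local coordinates.} There exist $\delta_0>0$ and an injective map $\Phi:[0,1]^m\times[-1,1]\to\T$, which multiplies volumes by a constant, with the following property. For every $g:\R^m\to\R$ with $\|g\|_{s,\infty}\leq\delta_0$, some $A_g\in\A$ satisfies $\Phi^{-1}(A_g)=\{(y,z):z\leq g(y)\}$. Indeed, in cases (a), (b) and (c) of Definition~\ref{def:coll} we may take $\Phi(y,z)$ equal to
\[
\frac{\mathbf e}{2}+\frac{Oy+z\mathbf e}{4d},\qquad\Big(y,\ \frac12+\frac{z-|y|^2}{4d}\Big),\qquad\Big(y,\ \frac{1+z}{2}\Big)
\]
respectively, where $\mathbf e=(1,\dots,1)$ and $O$ is a linear isometry from $\R^m$ onto $\mathbf e^\perp$. We work in the coordinates $(y,z)$.

\medskip

\noindent{\bf Truncation of functions.} For $f\in C_c^\infty(\R^m)$, let $\mathcal Mf$ be the Hardy--Littlewood maximal function of $\sum_{k\leq s}|D^kf|$. The maximal theorem gives
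\begin{equation}\label{eq:HL}
|\{\mathcal Mf>\lambda\}|\leq C\lambda^{-2}\|f\|_{H^s}^2.
\end{equation}
We use the following standard form of the Lusin property of Sobolev functions: \emph{for every $\lambda>0$ there is a function $\widetilde f$ with $\|\widetilde f\|_{s,\infty}\leq C_0\lambda$ which equals $f$ on $\{\mathcal Mf\leq\lambda\}$}. It results from the pointwise inequalities of \cite{BH} and Whitney's extension theorem \cite[Chapter VI, Theorem 4]{St}. We fix $\lambda=\delta_0/C_0$.

\medskip

\noindent{\bf Selection of scales.} The next lemma is a familiar device in chaining arguments (see \cite{Ta21}).

\begin{lemma}\label{lem:select}
Let $(a_j)$ be a finite family of positive numbers indexed by integers, let $\delta>0$, and let $K\geq1$ be an integer. There is a set $\J$ of indices such that $\sum_{j\in\J}a_j\geq c(\delta,K)\sum_ja_j$ and, for distinct $j,k\in\J$,
\[
|j-k|\geq K,\qquad a_k\leq2^{\delta|j-k|}a_j.
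\]
\end{lemma}

\begin{proof}
Keep the indices $j$ such that $a_k\leq2^{\delta|j-k|}a_j$ for all $k$. Given $k$, an index $j$ which maximizes $a_j2^{-\delta|j-k|}$ is kept, by the triangle inequality, and it satisfies $a_k\leq2^{-\delta|j-k|}a_j$. The kept indices thus carry a fixed proportion of the sum. Retain the best residue class modulo $K$.
\end{proof}

\subsection{Construction of an exceptional set}

Let $S(X)$ be the supremum of $\EE[\max_{A\in\A'}|X_A|]$ over the finite subcollections $\A'\subseteq\A$.

\begin{proposition}\label{prop:lower}
Let $X$ be a symmetric L\'evy process whose L\'evy measure is carried by $[-1,1]$. If $I(X)=\infty$, then $S(X)\geq c$.
\end{proposition}

\begin{proof}
We treat two cases in parallel.

In \emph{Case I}, $r<2$ or $\sigma>0$. Here we take $\kappa(\tau)=\tau^2$, whatever the value of $r$, and we put $V_j=U(2^{-j})$ and $a_j=(2^{-j\alpha}V_j)^{2r/(r+2)}$.

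In \emph{Case II}, $r\geq2$ and $\sigma=0$. We put $V_j=\nu(2^{-j}<|x|\leq2^{1-j})$ and $a_j=\Psi_r(2^{-j\alpha}V_j)$.

In both cases $\sum_{j\geq1}a_j=\infty$. This is clear in Case I. In Case II we have $1<\alpha\leq3/2$, so
\[
u(2^{-j})\leq C\sum_{k\geq1}2^{-|j-k|/2}\,2^{-k\alpha}V_k.
\]
By (\ref{eq:Psi}) and subadditivity, this gives $I(X)\leq C\sum_ka_k$.

\medskip

\emph{Step 1: the scales.} Let $\eta>0$ be a small constant, to be fixed in terms of $\A$ only. The other constants below do not depend on $\eta$. Put $\delta=1/(4m)$ and $w_j=\min(a_j,\eta)$. The series $\sum w_j$ still diverges if we keep only the $j$ with $w_j\geq2^{-\delta j}$. Apply Lemma~\ref{lem:select} to a long finite part of it, with $K=5m$, and then discard some indices. We obtain a finite set $\J$ with the separation properties of the lemma and
\[
\eta\leq\sum_{j\in\J}w_j\leq2\eta.
\]
For $j\in\J$, define $\tau_j$, $\ell_j\leq1$ and $h_j$ by
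\[
\kappa(\tau_j)=w_j,\qquad w_j\ell_j^m=2^{-j},\qquad h_j=\tau_j\ell_j^s=\tau_jw_j^{-1/r}2^{-j/r}.
\]
By (\ref{eq:slab}) in Case I and (\ref{eq:key}) in Case II,
\begin{equation}\label{eq:rich}
\ell_j^mh_jV_j\geq c.
\end{equation}
The factors $\tau_j$ and $w_j^{-1/r}$ vary in opposite directions, each by at most the same factor as $w_j$. For $j<k$ in $\J$, we therefore have $h_k/h_j\leq2^{(\delta-1/r)(k-j)}\leq1/5$. Hence
\begin{equation}\label{eq:margin}
\sum_{k\in\J,\,k>j}h_k\leq h_j/4.
\end{equation}
For small $\eta$ we also have $\sum_{j\in\J}h_j\leq1/2$. Choose a family $\mathcal Q_j$ of at least $(2\ell_j)^{-m}$ non-overlapping cubes of side $\ell_j$ in $[0,1]^m$. For $Q\in\mathcal Q_j$, let $Q'$ be the concentric cube of side $\ell_j/3$.

\medskip

\emph{Step 2: the bumps.} Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[-1/2,1/2]^m$ and supported in $[-1,1]^m$. Given $Q\in\mathcal Q_j$ and $y_Q\in Q'$, write $\chi_\rho=\chi((\cdot-y_Q)/\rho)$. We define $\varphi_Q$ as follows.
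\begin{itemize}
\item In Case I, $y_Q$ is the centre of $Q$ and $\varphi_Q=h_j\chi_{\ell_j/3}$. It equals $h_j$ on $Q'$.
\item In Case II with $r>2$, $\varphi_Q=h_j\chi_\rho$ with $\rho=C_4h_j^{1/s}$, for a large constant $C_4$.
\item In Case II with $r=2$, $\varphi_Q=h_jL^{-1}\sum_{k=1}^L\chi_{2^{-k}\ell_j/3}$, where $L=\lceil\frac1{2s}\log_2(1/\tau_j)\rceil$.
\end{itemize}
If $\eta$ is small, then $\varphi_Q$ is supported in $Q$ and
\begin{equation}\label{eq:bump}
0\leq\varphi_Q\leq h_j=\varphi_Q(y_Q),\qquad\sum_{k\leq s}|D^k\varphi_Q|\leq\frac\lambda2,\qquad\|\varphi_Q\|_{H^s}^2\leq Cw_j\ell_j^m.
\end{equation}
Indeed, in the three cases the derivatives are at most $C\tau_j$, $CC_4^{-s}$ and $C\tau_j^{1/2}$. The energies are at most $C\tau_j^2\ell_j^m$, $Ch_j^r$ and $Ch_j^2/L$. For the last bound we use that $m=2s$ and that the derivatives of the $L$ terms have non-overlapping supports.

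\medskip

\emph{Step 3: the exploration.} We go through $\J$ in increasing order and define functions $g_j$. Let $f_j^-=\sum_{k<j}g_k$. For $Q\in\mathcal Q_j$, consider the slab
\[
B_Q=\{(y,z):\ y\in Q',\ |z-f_j^-(y)|<h_j/2\},
\]
whose volume is deterministic and of order $\ell_j^mh_j$. We attach to it a real variable $\xi_Q$ and a probability measure $\mu_Q$ on $B_Q$.

In Case I, $\xi_Q$ has the sign of $X_{B_Q}$, with ties broken by a fair coin. Its modulus is the mean absolute value of $X$ on a set of volume $|B_Q|$. The measure $\mu_Q$ is uniform.

In Case II, choose uniformly at random one of the jumps located in $B_Q$ with $2^{-j}<|x|\leq2^{1-j}$. Let $\xi_Q$ be its value and let $\mu_Q$ be the Dirac mass at its location $(y_Q,z_Q)$. If there is no such jump, put $\xi_Q=0$ and choose $\mu_Q$ and $y_Q$ arbitrarily.

In both cases, we put
\[
g_j=\sum_{Q\in\mathcal Q_j}\operatorname{sgn}(\xi_Q)\,\varphi_Q,\qquad f=\sum_{j\in\J}g_j.
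\]
If $\xi_Q\neq0$, then (\ref{eq:margin}) shows that
\begin{equation}\label{eq:side}
\operatorname{sgn}(\xi_Q)\,(f(y)-z)\geq h_j/4\quad\text{for $\mu_Q$-almost every }(y,z).
\end{equation}

Each stage examines a fresh part of the noise. In Case II this is because the ranges of jump sizes are disjoint. In Case I, every later slab lies within vertical distance $h_j/4$ of the graph of $f_j^-+g_j$, by (\ref{eq:margin}). Above $Q'$, this graph is at distance at least $h_j/2$ from $B_Q$. So all the slabs are disjoint.

Let $\mu_Q'$ be the $y$-marginal of $\mu_Q$. The shear by $f_j^-$ preserves volume. It follows that the families $(g_j,(|\xi_Q|\mu_Q')_{Q\in\mathcal Q_j})$ are independent for different $j$, and that each $g_j$ is symmetric. Moreover, the mean of the measure $|\xi_Q|\mu_Q'$ is $e_j$ times the uniform law on $Q'$, where $e_j=\EE|\xi_Q|$. We claim that
\begin{equation}\label{eq:gain}
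e_j\geq c\,2^{-j}=c\,w_j\ell_j^m.
\end{equation}
In Case II this follows at once from (\ref{eq:rich}). In Case I, write $\EE[e^{itX_B}]=e^{-|B|\psi(t)}$. The average of $\psi$ over $[0,2^j]$ is at least $cU(2^{-j})$. Hence there is $t\leq2^j$ with $|B_Q|\psi(t)\geq c$, and we conclude by the inequality $|v|\geq(1-\cos tv)/t$.

\medskip

\emph{Step 4: the conditional mean.} In Case I, let $\mathcal G$ be generated by the $\xi_Q$. In Case II, let $\mathcal G$ be generated by the locations and moduli of all jumps, the random choices, and the $\xi_Q$. For every fixed Borel set $A$,
\begin{equation}\label{eq:cond}
\EE[X_A\mid\mathcal G]=M(A),\qquad\text{where }M=\sum_{j\in\J}\sum_{Q\in\mathcal Q_j}\xi_Q\,\mu_Q.
\end{equation}
In Case II, this holds because the signs of the jumps which were not chosen remain symmetric given $\mathcal G$. In Case I, each atom of $\mathcal G$ prescribes the signs of $X$ on finitely many fixed disjoint sets. The noise outside these sets remains centred. Inside them we use $\EE[X_{B'}\mid X_B]=X_B|B'|/|B|$ for $B'\subseteq B$.

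\medskip

\emph{Step 5: conclusion.} By the Arzel\`a--Ascoli theorem, the ball $\{\|g\|_{s,\infty}\leq\delta_0\}$ contains a finite $\frac18\min_jh_j$-net for the uniform norm on $[0,1]^m$. Let $\A'$ consist of the corresponding sets $A_g$. Let $E=\{\mathcal Mf>\lambda\}$. The truncation $\widetilde f$ belongs to the ball and equals $f$ outside $E$. Let $g$ be a point of the net nearest to $\widetilde f$.

By (\ref{eq:side}), for $\mu_Q$-almost every $(y,z)$ with $y\notin E$, the point $(y,z)$ lies in $A_g$ if $\xi_Q>0$, and outside $A_g$ if $\xi_Q<0$. Therefore
\begin{equation}\label{eq:pathwise}
\max_{A\in\A'}M(A)\geq\sum_{j\in\J}\sum_{Q\in\mathcal Q_j}\big(\xi_Q^+-|\xi_Q|\,\mu_Q'(E)\big).
\end{equation}

By (\ref{eq:bump}), $\mathcal Mg_j\leq\lambda/2$. So $E$ is contained in $E_j=\{\mathcal M(f-g_j)>\lambda/2\}$, which is independent of the measures $|\xi_Q|\mu_Q'$, $Q\in\mathcal Q_j$. The $g_k$ are independent and centred, so (\ref{eq:HL}) and (\ref{eq:bump}) give
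\[
\EE|E_j|\leq C\sum_{k\in\J}\EE\|g_k\|_{H^s}^2\leq C\eta.
\]
Hence
\[
\EE\sum_{Q\in\mathcal Q_j}|\xi_Q|\,\mu_Q'(E)\leq e_j(3/\ell_j)^m\,\EE|E_j|\leq C\eta\,e_j\,\#\mathcal Q_j.
\]
We now fix $\eta$ so small that this last factor $C\eta$ is at most $1/4$. Since $\EE[\xi_Q^+]=e_j/2$, it follows from (\ref{eq:cond}), (\ref{eq:pathwise}) and (\ref{eq:gain}) that
\[
S(X)\geq\EE\max_{A\in\A'}M(A)\geq\frac14\sum_{j\in\J}e_j\,\#\mathcal Q_j\geq c\sum_{j\in\J}w_j\geq c\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (i)$\Rightarrow$(iii) in Theorem~\ref{th:main}]
By (i), the variables $\max_{A\in\A'}|X_A|$, with $\A'$ finite, are bounded in probability. This remains true if we subtract an independent copy of $X$, and then remove the finitely many jumps of modulus larger than $1$. These operations double $U$ and then change it by a bounded function, so they do not affect the finiteness of $I$. We may thus assume that $X$ is symmetric, with jumps bounded by $1$.

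Write $X$ as a sum of $n$ i.i.d.\ symmetric L\'evy processes and let $n\to\infty$. Hoffmann-J{\o}rgensen's inequality \cite[Proposition 6.8]{LT} shows that $\EE\max_{A\in\A'}|X_A|\leq C(1+t)$ as soon as $\PP(\max_{A\in\A'}|X_A|>t)\leq1/16$. Hence $S(X)<\infty$.

If $I(X)$ were infinite, so would be $I(X/T)$ for every $T\geq1$. Proposition~\ref{prop:lower} would then give $S(X)\geq cT$ for every $T\geq 1$, a contradiction.
\end{proof}

\section{Application: greedy lattice animals and last passage percolation}\label{sec:appl}

\subsection{The criterion for linear growth}

Let $(\xi_v)_{v\in\Z^d}$, $d\geq2$, be independent copies of a variable $\xi\geq0$. The weight of a set of sites is the sum of its $\xi_v$. Let $G_n$ be the largest weight of a connected set of $n$ sites containing the origin. Let $L_n$ be the largest weight of a coordinatewise nondecreasing nearest-neighbour path from $0$ to $n\mathbf e$, the last site being omitted. Thus $L_n\leq G_{dn}$. Put
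\[
q=\frac{2d}{d+1},\qquad\|\xi\|_*=\Big(\int_0^\infty\big(x^d\,\PP(\xi>x)\big)^{2/(d+1)}\frac{dx}{x}\Big)^{1/q}.
\]
This is the quasi-norm of the Lorentz space $L^{d,q}$. In this section, constants depend only on $d$.

\begin{theorem}\label{th:animals}
The deterministic limits $G=\lim G_n/n$ and $L=\lim L_n/n$ exist almost surely in $[0,\infty]$, and
\[
c\|\xi\|_*\leq L\leq d\,G\leq C\|\xi\|_*.
\]
In particular, each of them is finite if and only if $\|\xi\|_*<\infty$. Moreover,
\begin{equation}\label{eq:maxanimal}
\Big\|\sup_{n\geq1}\frac{G_n}{n}\Big\|_{L^q}\leq C\|\xi\|_*.
\end{equation}
\end{theorem}

\begin{example}
If $\PP(\xi>x)\asymp x^{-d}(\log x)^{-\beta}$ for large $x$, the growth is linear if and only if $\beta>(d+1)/2$. The moment condition $\EE[\xi^d]<\infty$ corresponds to $\beta>1$, and Martin's condition to $\beta>d$.
\end{example}

Let $\xi^*(t)=\inf\{x\geq0:\PP(\xi>x)\leq t\}$. For $j\geq1$, put $x_j=\xi^*(2^{-j})$ and $w_j=2^{-j/d}x_j$. The usual two expressions of a Lorentz quasi-norm give
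\[
\|\xi\|_*^q\asymp\sum_{j\geq1}w_j^q.
\]
We also put $\theta=(d-1)/d$, so that $q=2/(2-\theta)$.

\subsection{Proof of the upper bound}

Let $\mathcal F$ be the set of $1$-Lipschitz maps $f:[0,1]\to\R^d$ with $f(0)=0$. For a dyadic interval $I$, let $b_I$ be the uniform distance on $I$ between $f$ and its affine interpolant at the endpoints of $I$. Put $\beta_I=b_I/|I|\leq1$ and $\lambda_I=(|I|\,b_I^{d-1})^{-1}\in[1,\infty]$. We have (see Appendix~\ref{app:square})
\begin{equation}\label{eq:jones}
\sum_I|I|\,\beta_I^2\leq C.
\end{equation}

\begin{lemma}\label{lem:count}
Let $\lambda>0$, and let $\Lambda$ be a random subset of $\R^d$ such that $\EE[e^{\#(\Lambda\cap B)}]\leq e^{2\lambda|B|}$ for all Borel sets $B$. There is a variable $Z\geq0$ with $\lambda^{-1/d}\|Z\|_{L^q}\leq C\min(\lambda,1/\lambda)^{1/(2d)}$ such that, for all $f\in\mathcal F$,
\[
\#\big(\Lambda\cap f([0,1])\big)\leq Z+C\sum_{I:\,\lambda_I<\lambda}(\lambda/\lambda_I)^{1/(2d)}.
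\]
\end{lemma}

\begin{proof}
If $\lambda<1$, let $Z$ be the number of points in the closed unit ball. Then $\EE[Z^q]\leq C\,\EE[e^Z-1]\leq C\lambda$, and $1/q-1/d\geq1/(2d)$.

Assume that $\lambda\geq1$, and put $h_I=(\lambda|I|)^{-1/(d-1)}$. Starting from $[0,1]$, split an interval $I$ into halves whenever $b_I>h_I$, that is, whenever $\lambda_I<\lambda$. A split interval has $h_I<|I|$. So the procedure stops, and each final interval $J$ satisfies $b_J\leq h_J\leq4|J|$.

Round $f(1)$ to the grid $h_{[0,1]}\Z^d$. For each split interval $I$, round the value of $f$ at its midpoint to $h_I\Z^d$, and let $D_I=\lceil b_I/h_I\rceil$. The \emph{record} $\omega$ of $f$ consists of the split intervals, the rounded values and the $D_I$. Put
\[
H(\omega)=\sum_{I\text{ split}}(1+\log D_I)\leq C\sum_{I:\,\lambda_I<\lambda}(\lambda/\lambda_I)^{1/(2d)}.
\]

Since $h_I$ increases when $I$ is halved, the rounding errors at the endpoints of $I$ are at most $Ch_I$. Given $D_I$ and the earlier data, there are thus at most $(CD_I)^d$ choices for the rounded midpoint value, and four choices for the halves to be split. There are at most $C\lambda^2$ choices for the rounded value of $f(1)$. By induction on the depth of the tree of split intervals, $\sum_\omega e^{-C_5H(\omega)}\leq C\lambda^2$ for a large constant $C_5$.

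On a final interval $J$, the curve stays within $Ch_J$ of the segment joining the rounded values at the endpoints. This tube has volume at most $C|J|h_J^{d-1}=C/\lambda$. The curve therefore lies in a set $B_\omega$, determined by its record, with $\lambda|B_\omega|\leq C(1+H(\omega))$. For a large constant $C_6$, let
\[
Z=\log\Big(1+\sum_\omega\exp\big(\#(\Lambda\cap B_\omega)-C_6H(\omega)\big)\Big).
\]
Then $\EE[e^Z]\leq C\lambda^2$, so $\|Z\|_{L^q}\leq C(1+\log\lambda)$. Finally, $\#(\Lambda\cap B_\omega)\leq Z+C_6H(\omega)$ for every $\omega$.
\end{proof}

\begin{proof}[Proof of (\ref{eq:maxanimal})]
By homogeneity we may assume that $\sum_jw_j^q=1$. Write $\xi_v=\xi^*(V_v)$ with $V_v$ uniform on $(0,1)$. Then $\xi_v\leq\sum_{j\geq 1}x_j\one_{\{V_v\leq2^{1-j}\}}$.

Attach to each site $v$ an independent uniform point $p_v$ of $v+[0,1)^d$. If $\Gamma\ni0$ is connected and has $n$ sites, a tour of a spanning tree gives a curve starting at $0$, of length at most $C_7n$, which visits every $p_v$ with $v\in\Gamma$. After division by $C_7n$, this curve is the image of some $f\in\mathcal F$. The set $\{p_v/(C_7n):V_v\leq2^{1-j}\}$ satisfies the hypothesis of Lemma~\ref{lem:count} with
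\[
\lambda=\lambda_j=2^{1-j}(C_7n)^d.
\]
Let $Z_{j,n}$ be the corresponding variable. We have $x_j\leq Cn\,w_j\lambda_j^{-1/d}$ and $\lambda_I^{-1/d}=|I|\beta_I^\theta$. Therefore
\begin{equation}\label{eq:Gn}
\frac{G_n}{n}\leq CR_n+C\sup_{f\in\mathcal F}\ \sum_{(j,I):\,\lambda_I<\lambda_j}w_j|I|\,\beta_I^\theta\,(\lambda_I/\lambda_j)^{1/(2d)},
\end{equation}
where $R_n=\sum_jw_j\lambda_j^{-1/d}Z_{j,n}$.

We split the double sum in two. The terms with $w_j\leq\beta_I^{2-\theta}$ contribute at most $C\sum_I|I|\beta_I^2\leq C$, by summing first over $j$ and using (\ref{eq:jones}).

For the other terms, fix $j$ and group the intervals with $|I|=2^{-i}$ and $2^{-k-1}<\beta_I\leq2^{-k}$. Each group has total length at most $1$, and $\lambda_I\asymp2^{di+(d-1)k}$ on it. For fixed $k$, the sum over $i$ is geometric, and is at most $Cw_j2^{-k\theta}$. Only the $k$ with $2^{-k}\leq2w_j^{1/(2-\theta)}$ occur. These terms thus contribute at most $C\sum_jw_j^{1+\theta/(2-\theta)}=C\sum_jw_j^q=C$.

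It remains to bound $R_n$. For $n=2^k$, Lemma~\ref{lem:count} gives $\|R_n\|_{L^q}\leq C\sum_jw_j2^{-|j-dk|/(2d)}$. By Young's convolution inequality, $\sum_k\EE[R_{2^k}^q]\leq C$. Since $G_n$ is nondecreasing in $n$, (\ref{eq:maxanimal}) follows from (\ref{eq:Gn}).
\end{proof}

\subsection{Proof of the lower bound}

By the superadditive ergodic theorem, applied to truncated weights if necessary, $L_n/n$ converges almost surely to $L=\sup_n\EE[L_n]/n$.

\begin{proposition}\label{prop:lpp}
We have $L\geq c\|\xi\|_*$.
\end{proposition}

\begin{proof}
Take a Poisson process of points $(p,V)$ of unit intensity in $\R^d\times(0,1)$, and give the point $p$ the weight $\xi^*(V)$. The largest weight in a cell $v+[0,1)^d$, taken to be $0$ if the cell is empty, exceeds $x$ with probability $1-e^{-\PP(\xi>x)}$. It is thus stochastically smaller than $\xi$, and we may use it in place of $\xi_v$. The points of \emph{level} $j$ are those with $2^{-j-1}<V\leq2^{-j}$. They have weight at least $x_j$, and different levels are independent.

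Apply Lemma~\ref{lem:select} to any finite family of positive terms $w_j^q$, with $\delta=1/d$ and a large constant $K$. By homogeneity, it suffices to prove that $L\geq c$ when the resulting set $\J$ satisfies $\sum_{j\in\J}w_j^q=1$. Put
\[
\tau_j=w_j^{q/2}/100,\qquad\ell_j=2^{j/d}\tau_j^{-\theta}\geq10.
\]
Then $2^{-j}\ell_j(\tau_j\ell_j)^{d-1}=1$ and $x_j/\ell_j=w_j\tau_j^\theta\geq cw_j^q$. For $j<k$ in $\J$, we have $\ell_j/\ell_k\leq2^{-(k-j)/(2d)}$. We choose $K$ so that $\sum_{k\in\J,\,k>j}\ell_j/\ell_k\leq1/100$.

Let $n$ be much larger than all the $\ell_j$. We construct a piecewise affine map $f:[0,n]\to\mathbf e^\perp$, together with a set of \emph{nodes} containing its break points. We start from $f=0$ with no nodes, and go through $\J$ in decreasing order.

At stage $j$, consider the intervals $[a\ell_j,(a+1)\ell_j]\subseteq[0,n]$ with $a$ an integer. Call such an interval \emph{free} if its interior contains no node and $|f'|\leq1/4$ on it. For each free interval, look for a point $t\mathbf e+z$ of level $j$, with $z\in\mathbf e^\perp$, such that $t$ is in the middle third of the interval and $|z-f(t)|\leq\tau_j\ell_j$. Given the earlier stages, such a point exists with probability at least $c$. If so, select one. Add to $f$ the tent function, supported in the interval and with apex at $t$, which makes $f(t)=z$. Declare $t$ and the two endpoints to be nodes.

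The tent has slope at most $3\tau_j$, so $|f'|\leq1/2$ throughout. Its derivative has mean zero on an interval where $f'$ was constant. Hence it increases $\int|f'|^2$ by at most $9\tau_j^2\ell_j$, and at all times
\[
\int_0^n|f'|^2\leq9n\sum_{j\in\J}\tau_j^2\leq n/1000.
\]
The set where $|f'|>1/4$ therefore has length at most $n/50$. There are at most $3n/(100\ell_j)$ nodes before stage $j$. So at least $n/(2\ell_j)$ intervals are free at that stage, and the expected total weight of the selected points is at least
\[
c\,n\sum_{j\in\J}x_j/\ell_j\geq c\,n.
\]

The value of $f$ at a node never changes, so all the selected points lie on the final curve $t\mapsto t\mathbf e+f(t)$. This curve joins $0$ to $n\mathbf e$, and each of its coordinates increases at rate at least $1/2$. The selected times are at distance at least $3$ from each other and from $n$. The selected points thus lie in distinct cells, which belong to one nondecreasing path from $0$ to $n\mathbf e$ and differ from its last site. This gives $\EE[L_n]\geq cn$.
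\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:animals}]
If $\|\xi\|_*=\infty$, then $L=\infty$ by Proposition~\ref{prop:lpp}. Since $G_n$ is nondecreasing and $L_n\leq G_{dn}$, we get $G_n/n\to\infty$ almost surely.

Assume that $\|\xi\|_*<\infty$. For bounded weights, $G_n/n$ converges almost surely to a constant, by the theorem of Gandolfi and Kesten \cite{GK}. With an obvious notation,
\[
0\leq G_n(\xi)-G_n(\min(\xi,T))\leq G_n((\xi-T)^+),
\]
and $\|(\xi-T)^+\|_*\to0$ as $T\to\infty$ by dominated convergence. Applying (\ref{eq:maxanimal}) to $(\xi-T)^+$ shows that $G_n/n$ converges almost surely to a constant. The inequalities now follow from (\ref{eq:maxanimal}) and Proposition~\ref{prop:lpp}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:param}}\label{app:param}

For subgraphs, we take for $f_A$ the defining function, completed by zero coordinates. The statement is then clear.

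For a lower layer $A$ and $y\in\mathbf e^\perp$, put $F_A(y)=\max_{a\in A}\min_j(a_j-y_j)$. This function is $1$-Lipschitz, and $A=\T\cap\{y+z\mathbf e:z\leq F_A(y)\}$. We restrict $F_A$ to a fixed cube containing the projection of $\T$, and rescale. This reduces the statement to the case of subgraphs.

For a convex set $A$, let $d_A$ be the distance to $A$, and let $\Sigma$ be the boundary of $[-1,2]^d$. The coordinates of $f_A$ are the restrictions of $d_A$ to the $2d$ faces of $\Sigma$, each identified with $[0,1]^m$. For $v\in\Sigma$, let $\pi(v)$ be the nearest point of $A$, and let $n(v)=(v-\pi(v))/d_A(v)$, which is the gradient of $d_A$. The map $\pi$ is $1$-Lipschitz and $1\leq d_A\leq C$ on $\Sigma$. So $n$ is Lipschitz, and $\|f_A\|_{2,\infty}\leq C$. For $e>0$, put
\[
Z(v,e)=\big\{p:\ |p-\pi(v)|\leq\sqrt e,\ \ |\langle n(v),p-\pi(v)\rangle|\leq e\big\}.
\]
This set has volume at most $Ce^{1+m/2}$. In the rest of the proof, constants may depend on $C_1$.

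Let $A'$ be as in the lemma and let $p\in A\triangle A'$. Project $p$ on the one of the two sets which does not contain it. Follow the ray from this projection through $p$ until it meets $\Sigma$, at a point $v$. Let $e=e_Q$, where $Q$ is a cube corresponding to $v$. We claim that $p\in Z(v,Ce)$.

If $p\in A'\setminus A$, then $p=\pi(v)+t\,n(v)$ with
\[
0\leq t=d_A(v)-|v-p|\leq d_A(v)-d_{A'}(v)\leq e.
\]
If $p\in A\setminus A'$, then $|v-p|\leq d_{A'}(v)\leq d_A(v)+e$. Hence
\[
2d_A(v)\langle n(v),\pi(v)-p\rangle+|\pi(v)-p|^2=|v-p|^2-d_A(v)^2\leq Ce,
\]
and both terms on the left are nonnegative. The claim follows in both cases.

Now let $v,v'\in\Sigma$ with $|v-v'|\leq\sqrt e$. Then $|\pi(v)-\pi(v')|$ and $|n(v)-n(v')|$ are at most $C\sqrt e$. By convexity,
\[
0\leq\langle n(v),\pi(v)-\pi(v')\rangle\leq\langle n(v)-n(v'),\pi(v)-\pi(v')\rangle\leq Ce.
\]
It follows that $Z(v',Ce)\subseteq Z(v,C'e)$ for a larger constant $C'$.

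Since $e_Q\leq C_1\ell_i^2$, the $2d$ copies of $Q$ in $\Sigma$ are covered by $C\ell_i^me_Q^{-m/2}$ balls of radius $\sqrt{e_Q}$ centred on $\Sigma$. Let $\Delta$ be the intersection of $\T$ with the union, over all $Q$, of the sets $Z(v,C'e_Q)$ attached to these centres. It does not depend on $A'$, it contains $A\triangle A'$, and its volume is at most $C\ell_i^m\sum_Qe_Q$. \qed

\section{Square function estimates}\label{app:square}

Both estimates are classical (compare \cite{Do,Jo}). We include their short proofs.

\begin{proof}[Proof of (\ref{eq:square})]
Extend $f$ to a function in $H^s(\R^m)$, and let $f=\sum_{k\geq0}f_k$ be its Littlewood--Paley decomposition, so that $\sum_k4^{sk}\|f_k\|_2^2\leq C$. Let $P_i$ act as $P_Q$ on each $Q\in\D_i$. Since $P_Q$ reproduces the polynomials of degree $s$, the Poincar\'e and Bernstein inequalities give
\[
\|f_k-P_if_k\|_{L^2([0,1]^m)}\leq C\min\big(1,2^{(k-i)(s+1)}\big)\|f_k\|_2.
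\]
Thus $2^{si}\|f-P_if\|_2\leq C\sum_k2^{-|i-k|}2^{sk}\|f_k\|_2$, and $\sum_i4^{si}\|f-P_if\|_2^2\leq C$. Finally, all norms on polynomials of degree at most $s$ are equivalent, so $\ell_k^mb_R^2\leq C\|P_kf-P_{k-1}f\|_{L^2(R)}^2$ for $R\in\D_k$.
\end{proof}

\begin{proof}[Proof of (\ref{eq:jones})]
Let $\delta_J$ be the distance between the value of $f$ at the midpoint of $J$ and the average of its values at the endpoints. The Haar expansion of $f'$ gives $\sum_J\delta_J^2/|J|\leq1$. By successive interpolation, $b_I\leq\sum_{k\geq0}\max\{\delta_J:J\subseteq I,\ |J|=2^{-k}|I|\}$. The Cauchy--Schwarz inequality with weights $2^{k/2}$ then yields
\[
\frac{b_I^2}{|I|}\leq C\sum_{k\geq0}2^{-k/2}\sum_{J\subseteq I,\ |J|=2^{-k}|I|}\frac{\delta_J^2}{|J|}.
\]
It remains to sum over $I$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} R. J. Adler and P. D. Feigin, On the cadlaguity of random measures, \emph{Ann. Probab.} 12 (1984), 615--630.

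\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan, Exact asymptotics for the 2D Euclidean random matching problem, arXiv:2609.08717.

\bibitem{BP} R. F. Bass and R. Pyke, The existence of set-indexed L\'evy processes, \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984), 157--172.

\bibitem{BM} W. Bednorz and R. Martynek, The suprema of infinitely divisible processes, \emph{Ann. Probab.} 50 (2022), 397--417.

\bibitem{BH} B. Bojarski and P. Haj{\l}asz, Pointwise inequalities for Sobolev functions and some applications, \emph{Studia Math.} 106 (1993), 77--92.

\bibitem{COPW} X. Cheng, F. Otto, M. Palmieri and A. Wachtel, A geometrically linear approximation of min-max optimal matching, arXiv:2609.08680.

\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, Greedy lattice animals I: upper bounds, \emph{Ann. Appl. Probab.} 3 (1993), 1151--1169.

\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985), 21--31.

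\bibitem{Du73} R. M. Dudley, Sample functions of the Gaussian process, \emph{Ann. Probab.} 1 (1973), 66--103.

\bibitem{Du79} R. M. Dudley, Lower layers in $\R^2$ and convex sets in $\R^3$ are not GB classes, in \emph{Probability in Banach Spaces II}, Lecture Notes in Math. 709, Springer, 1979, 97--102.

\bibitem{GK} A. Gandolfi and H. Kesten, Greedy lattice animals II: linear growth, \emph{Ann. Appl. Probab.} 4 (1994), 76--107.

\bibitem{GGN} S. Ganguly, V. Ginsburg and K. Nam, Last passage percolation in hierarchical environments, preprint, 2024.

\bibitem{HM} E. Herbin and E. Merzbach, The set-indexed L\'evy process: stationarity, Markov and sample paths properties, \emph{Stochastic Process. Appl.} 123 (2013), 1638--1670.

\bibitem{HR} E. Herbin and A. Richard, Local H\"older regularity for set-indexed processes, \emph{Israel J. Math.} 215 (2016), 397--440.

\bibitem{IM} G. Ivanoff and E. Merzbach, \emph{Set-Indexed Martingales}, Chapman \& Hall/CRC, 2000.

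\bibitem{Jo} P. W. Jones, Rectifiable sets and the traveling salesman problem, \emph{Invent. Math.} 102 (1990), 1--15.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{LS} T. Leighton and P. Shor, Tight bounds for minimax grid matching with applications to the average case analysis of algorithms, \emph{Combinatorica} 9 (1989), 161--187.

\bibitem{Ma02} J. B. Martin, Linear growth for greedy lattice animals, \emph{Stochastic Process. Appl.} 98 (2002), 43--66.

\bibitem{Ma04} J. B. Martin, Limiting shape for directed percolation models, \emph{Ann. Probab.} 32 (2004), 2908--2937.

\bibitem{Os} M. Ossiander, A central limit theorem under metric entropy with $L_2$ bracketing, \emph{Ann. Probab.} 15 (1987), 897--919.

\bibitem{RT} W. T. Rhee and M. Talagrand, Exact bounds for the stochastic upward matching problem, \emph{Trans. Amer. Math. Soc.} 307 (1988), 109--125.

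\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Ta21} M. Talagrand, \emph{Upper and Lower Bounds for Stochastic Processes: Decomposition Theorems}, 2nd ed., Springer, 2021.

\end{thebibliography}

\end{document}
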